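\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{const}[thm]{Construction}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{S^2_\infty}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\di}{\partial_\infty}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Fix}{\operatorname{Fix}}

\title{Tentacles on Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gabai and Oertel introduced \emph{essential laminations}, which generalize incompressible surfaces. We extend the fiber/quasi-Fuchsian alternative from surfaces to tight laminations of closed hyperbolic $3$-manifolds. It follows that an essential lamination has uniformly quasigeodesic leaves if and only if it is tight and genuine. This answers two questions from Calegari's problem list for tight genuine laminations. We also show that in any genuine lamination, tight or not, the limit sets of leaves have Hausdorff dimension bounded away from $2$.
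\end{abstract}

\maketitle

\section{Introduction}

Thurston \cite{Thu79} and Bonahon \cite{Bon86} showed that the geometry of a closed embedded incompressible surface in a closed hyperbolic $3$-manifold is decided by the topology of its complement. If the complement is a union of $I$-bundles, then the lifts of the surface accumulate on the whole sphere at infinity. Otherwise the surface is quasi-Fuchsian.

Gabai and Oertel \cite{GO89} introduced essential laminations as a common generalization of incompressible surfaces and taut foliations. Let $\Lambda$ be an essential lamination of a closed orientable hyperbolic $3$-manifold $M$, and let $\tL$ be its preimage in $\HH^3$. It is \emph{genuine} if some completed complementary region is not an $I$-bundle. It is \emph{tight} if the leaf space of $\tL$ is Hausdorff. Tight genuine laminations are the ones that occur in Agol's volume bound \cite{Ago99,Kue11} and in the circle actions of Calegari--Dunfield \cite{CD03}. We say that $\Lambda$ has \emph{uniformly quasigeodesic leaves} if the leaves of $\tL$, with their path metrics, are quasi-isometrically embedded in $\HH^3$ with common constants.

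Our main theorem determines exactly which laminations have this property.

\begin{thmA}[Tight Lamination Dichotomy]\label{Thm:main}
Let $\Lambda$ be a tight essential lamination of $M$. Then one of the following holds:
\begin{itemize}
\item (quasi-Fuchsian-like) $\Lambda$ is genuine and has uniformly quasigeodesic leaves;
\item (fiber-like) $\Lambda$ is not genuine, and every leaf of $\tL$ has limit set $\Sph$.
\end{itemize}
Conversely, an essential lamination with uniformly quasigeodesic leaves is tight and genuine.
\end{thmA}

This addresses the following two questions, which we paraphrase from Calegari's problem list.

\begin{ques}[Section~10 of \cite{Cal03}]\label{Que:cal}\
\begin{enumerate}
\item Does every essential lamination of $M$ have the \emph{continuous extension property}? That is, does the inclusion of each lifted leaf extend continuously to its circle at infinity?
\item If $M$ contains an essential lamination, does it contain one with quasigeodesic leaves?
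\end{enumerate}
\end{ques}

For a tight genuine lamination both answers are positive, and in (2) the given lamination already works. We do not answer these questions for laminations that are not tight. However, Theorem~\ref{Thm:main} shows that the uniform version of (2) is equivalent to a purely topological question, namely whether $M$ contains a tight genuine lamination.

\subsection{Foliations and Fenley's Limit Set Conjecture}
The closest earlier results on noncompact leaves concern foliations and flows. Fenley proved that no foliation of $M$ has uniformly quasigeodesic leaves \cite{Fen92}. Laminations that do have them were obtained from pseudo-Anosov flows, by Cannon--Thurston for suspensions \cite{CT07} and by Fenley for larger classes \cite{Fen99,Fen12,Fen16}. Fenley also proved the continuous extension property for $\RR$-covered foliations, for foliations with one-sided branching \cite{Fen12}, and for foliations almost transverse to quasigeodesic pseudo-Anosov flows \cite{Fen09}; see \cite{FLT26} for recent work on the last case. Theorem~\ref{Thm:main} needs no flow. Together with the $\RR$-covered theory it gives the following.

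\begin{cor}
Every tight essential lamination $\Lambda$ of $M$ has the continuous extension property. Moreover, $M$ then contains a lamination with uniformly quasigeodesic leaves, except possibly when $\Lambda$ extends to an $\RR$-covered foliation that is not co-orientable. This exception cannot occur if $H^1(M;\ZZ/2)=0$.
\end{cor}

\begin{proof}
Lifted leaves are quasi-isometric to $\HH^2$ \cite{Cand93}, so the genuine case follows from Theorem~\ref{Thm:main}. In the other case, fill the complementary $I$-bundles by parallel leaves. By Lemma~\ref{Lem:center}, one of any three leaves separates the other two, so the resulting foliation is $\RR$-covered. It has the continuous extension property by \cite{Fen12}. If it is co-orientable, it has a regulating pseudo-Anosov flow \cite{Cal00,Fen02}, whose stable singular foliation is quasi-isometric \cite{Fen12}. Splitting that foliation open gives the required lamination.
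\end{proof}

Fenley conjectured that a leaf of a taut foliation has limit set $\Sph$ only if the foliation is $\RR$-covered; see \cite{Fen98} and \cite[Section~10]{Cal03}. We prove the corresponding statement for genuine laminations, without assuming tightness.

\begin{thmA}[Small limit sets]\label{Thm:small}
Let $\Lambda$ be a genuine lamination of $M$. Then some leaf of $\tL$ has a hyperbolic half-space on each of its two sides. Moreover, there is $d<2$ such that the limit set of every leaf of $\tL$ has Hausdorff dimension at most $d$.
\end{thmA}

\subsection{Tentacles and the Plan of the Proof}
Our method comes from Kim's proof of the fixed point dichotomy for zippers \cite{Kim26}. To exclude a configuration at infinity, Kim cuts its pairwise unlinked translates by the limit circle of a quasi-Fuchsian subgroup. This gives a lamination on a closed surface, and the finite structure of its principal regions yields a contradiction. We apply this idea to the following configuration.

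A lifted interstitial annulus $Z$ of a genuine lamination joins two leaves, which run together on one side of $Z$ and diverge on the other. Suppose that the diverging half of one leaf shares a limit point with the other leaf, away from the ends of $Z$. We place many small translates of $Z$ on one side of a quasi-Fuchsian plane, with the shared limit points on the other side. The two leaves must then reach back to that plane, along rays that we call \emph{tentacles}. Next we push the plane outward until it cuts the translates of $Z$. The tentacles prevent the intersection curves from closing up. Each translate therefore contributes a definite amount to the principal regions of a lamination on a surface of fixed genus, which is impossible. This occupies Section~\ref{Sec:tentacles}, and Theorem~\ref{Thm:small} follows in Section~\ref{Sec:limit}.

If the leaves are not uniformly quasiconvex, there are leaves far from a base point that cut off visually large regions. These regions can be taken to be pairwise disjoint or nested. Sections~\ref{Sec:disjoint} and~\ref{Sec:nested} exclude the two cases when $\Lambda$ is tight and genuine.

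The surfaces are supplied by the following theorem.

\begin{thm}[Separating surface subgroups \cite{KM12,Mar13}]\label{Thm:KM}
Any two distinct points of $\Sph$ are separated by the limit circle of a quasi-Fuchsian closed surface subgroup of $\pi_1(M)$.
\end{thm}

\section{Topology of Laminations}

\subsection{Leaves and sides}
Write $G=\pi_1(M)<\operatorname{PSL}_2(\mathbb{C})$. The limit set of $X\subset\HH^3$ is denoted by $\di X$, and $X$ is \emph{full} if $\di X=\Sph$. A \emph{half-space} is always bounded by a geodesic plane.

We assume that $\Lambda$ has smooth leaves with continuously varying tangent planes \cite{Cal01}. We also assume that it is nowhere dense. This is achieved by blowing up countably many leaves, which affects none of the properties in our theorems. We use two basic facts from \cite{GO89}.
\begin{itemize}
\item[(L1)] Every leaf of $\tL$ is a properly embedded plane.
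\item[(L2)] $M$ has a finite cover by product charts for $\Lambda$ such that each leaf of $\tL$ meets each lifted chart in at most one plaque.
\end{itemize}
From now on, a \emph{leaf} is a leaf of $\tL$ unless it lies on a surface.

A \emph{side} is the closure of a component of the complement of a leaf. Sides are contractible, by the van Kampen and Mayer--Vietoris theorems. Two sides that miss a common point are disjoint or nested.

Let $C$ be a component of $\HH^3\setminus\tL$. Its closure is a contractible manifold whose boundary is a union of leaves. By (L2), a chart meets at most two of these leaves. For each boundary leaf $A$, let $V(A)$ be its side missing $C$. These \emph{sides of $C$} are pairwise disjoint, and their union is $\HH^3\setminus C$. We call $C$ a \emph{gut region} if the corresponding completed region of $M$ is not an $I$-bundle. This is so whenever $C$ has at least three sides.

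A closed embedded surface in a cover of $M$ can be made transverse to the lamination by a $C^0$-small isotopy. To do so, jiggle a fine triangulation with vertices off the lamination \cite{Thu74}. The isotopy can be supported away from a compact set near which the surface is already transverse. The intersection is then a nowhere dense lamination of the surface, in which distinct nearby strands lie in distinct plaques.

\begin{lem}[Shrinking a side]\label{Lem:shrink}
If a side $V$ is not full, then every half-space $H$ contains a translate of $V$.
\end{lem}

\begin{proof}
Pairs of fixed points of elements of $G$ are dense in $\Sph\times\Sph$. Apply a high power of an element whose repelling point is outside $\di V$ and whose attracting point is in the interior of $\di H$.
\end{proof}

\subsection{Tight laminations}
Tightness means the following: if $x_n\to x$ and $y_n\to y$ in $\HH^3$, and $x_n,y_n$ lie in a common leaf for each $n$, then $x,y$ lie in a common leaf. We include proofs of two standard consequences.

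\begin{lem}[Uniform properness]\label{Lem:proper}
If $\Lambda$ is tight, then for each $r$ there is $r'$ such that any two points of a leaf at distance at most $r$ in $\HH^3$ are at distance at most $r'$ in the leaf.
\end{lem}

\begin{proof}
Take a sequence of counterexamples $x_n,y_n\in L_n$. After translating, we may assume that they converge to points $x,y$, which lie in one leaf. By holonomy, a leafwise path from $x$ to $y$ gives paths of bounded length in $L_n$ from $x_n$ to a chart about $y$. By (L2) these paths end in the plaque of $y_n$, a contradiction.
\end{proof}

\begin{lem}[Centers]\label{Lem:center}
If $\Lambda$ is tight, then any three pairwise disjoint sides $W_1,W_2,W_3$ lie in three distinct sides of one gut region.
\end{lem}

\begin{proof}
We first note that the union $O$ of a strictly increasing sequence of sides $D_n$ is either $\HH^3$ or the interior of a side. Indeed, $O$ is open, and each point of its frontier is the limit of a sequence $x_n\in\partial D_n$. By tightness a nonempty frontier lies in one leaf. That leaf misses $O$, since a leaf meeting $D_n$ is contained in $D_n$. So $O$ is a component of its complement.

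Let $\cS$ be the family of sides that contain $W_1$ and miss $W_2\cup W_3$. It is linearly ordered by inclusion. If it had no largest member, its union would be the interior of a side $U$. If $\partial U$ met $W_2$, then $W_2$ would be the side opposite to $U$ and would contain $W_3$. The same holds with $W_2$ and $W_3$ exchanged. So $U\in\cS$, a contradiction. Thus $\cS$ has a largest member $U$.

Suppose that leaves $L_n$ outside $U$ converge monotonically to $\partial U$ in a chart. Their sides $D_n$ missing $U$ increase, and by the first paragraph their union is $\HH^3\setminus U$. For large $n$ the interior of $D_n$ contains $\partial W_2$ and $\partial W_3$. The side opposite to $D_n$ is then a larger member of $\cS$, which is impossible. Hence $U$ is a side of a complementary region $C$.

Each of $W_2,W_3$ lies in a side of $C$ other than $U$. If they lay in the same side, the opposite side would again be a larger member of $\cS$.
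\end{proof}

\subsection{Guts, strips and faces}
Assume that $\Lambda$ is genuine, and consider the completed complementary regions in $M$ that are not $I$-bundles. Their union is $\cG\cup\cI$, where $\cG$ is compact, $\cI$ is an $I$-bundle with no compact component, and $\cG\cap\cI$ is a finite union of vertical annuli \cite{GO89,GK98}. The lengths of the fibers tend to zero toward the ends of $\cI$. By (L2), every lifted fiber therefore joins two distinct leaves. A null-homotopic annulus of $\cG\cap\cI$ cuts off a component $D^2\times I$ of $\cG$, which we add to $\cI$. So we may assume that the annuli are $\pi_1$-injective.

Among such decompositions, fix one that minimizes the sum of $2\,\mathrm{genus}-1$ over the components of $\partial\cG$ other than spheres.

The components of the preimages of $\cG$, $\cI$ and $\cG\cap\cI$ in the closures of gut regions are called \emph{guts}, \emph{interstices} and \emph{strips}. A strip is a copy of $\RR\times[0,1]$ whose boundary lines lie in distinct leaves. It separates the closure of its gut region $C$. The guts and interstices of $C$ are thus the vertices of a tree $T_C$, whose edges are the strips. The vertices met by a boundary leaf $A$ span a subtree $T_A$.

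If $A$ meets a gut $Q$, then $F=A\cap Q$ is connected, since a path in $A$ that leaves $Q$ through a strip must return through the same line. We call $F$ a \emph{face} of $Q$, and say that a strip is \emph{on} $F$ if it contains a boundary line of $F$. Guts, strips and faces form locally finite families with finitely many $G$-orbits, and each has a cocompact stabilizer. If a face has one boundary line, then it has at least two, because it is the universal cover of a compact surface other than a disk.

\begin{lem}[Reduced guts]\label{Lem:reduced}
Two distinct strips of one gut never join the same pair of leaves. Consequently, two leaves share at most one interstice.
\end{lem}

\begin{proof}
Two such strips of $Q$ give a loop in $\partial Q$ that crosses each of them once and meets no other strip. Its projection is essential in $\partial\cG$ and null-homotopic in $\cG$. The loop theorem, in the form \cite[Theorem~4.10]{Hem76}, gives a compressing disk for $\partial\cG$ whose boundary crosses the annuli at most twice.

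Faces and annuli are $\pi_1$-injective, so there is at least one crossing. There cannot be exactly one, since a strip joins distinct leaves. Hence a neighborhood of the disk can be added to $\cI$. After absorbing any components $D^2\times I$, this lowers the complexity of $\cG$, a contradiction.

If leaves $A,B$ share two interstices, then the path between them in $T_C$ lies in $T_A\cap T_B$. It passes through a gut by two strips that both join $A$ to $B$.
\end{proof}

\begin{lem}[Faces are quasiconvex]\label{Lem:faceQC}
The stabilizer of every face is convex cocompact. In particular, the faces are uniformly quasiconvex.
\end{lem}

\begin{proof}
By tameness \cite{Ago04,CG06} and the covering theorem \cite{Can96}, a finitely generated subgroup of infinite index in $G$ is convex cocompact or is virtually the fiber group of a finite cover of $M$. Suppose that the second case holds for a face $F$ in $\overline C$. Then $F$ is an entire leaf. Choose a fiber group $\Gamma_0$ of finite index in its stabilizer that preserves $C$.

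The closed surface $F/\Gamma_0$ separates the two ends of $\HH^3/\Gamma_0$, and its translates under the normalizer of $\Gamma_0$ exit both ends. Hence $\overline C/\Gamma_0$ is compact. The corresponding region of $M$ is then compact, and a boundary component carries a finite index subgroup of its fundamental group. It is an $I$-bundle by \cite[Theorem~10.5]{Hem76}, a contradiction.
\end{proof}

\subsection{The four regions at a strip}\label{Sec:four}
Let $Z$ be a strip of a gut $Q\subset\overline C$, joining leaves $A_1$ and $A_2$. Write $V_i=V(A_i)$ and $a_i=Z\cap A_i$. Let $g\ne1$ be an element of $G$ preserving $Z$, $a_1$ and $a_2$. Then $Z$ lies within bounded distance of the axis of $g$.

The line $a_i$ divides $A_i$ into closed half-planes $A_i^+$ and $A_i^-$, where $A_i^+$ contains $A_i\cap Q$. The part of $\HH^3$ between $A_1$ and $A_2$ is simply connected. So $Z$ cuts it into two closed regions $Y^+=Y^+(Z)$ and $Y^-=Y^-(Z)$, with
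\[
\partial Y^\pm=A_1^\pm\cup Z\cup A_2^\pm,
\qquad
\HH^3=V_1\cup V_2\cup Y^+\cup Y^-.
\]
The region $Y^+$ contains $Q$, and $Y^-$ contains the interstice adjacent to $Z$. Any side $V(B)$ of $C$ other than $V_1,V_2$ lies in the interior of $Y^+$ or of $Y^-$. It lies in $Y^+$ if $B$ meets $Q$.

\begin{lem}[Diverging and parallel halves]\label{Lem:halves}\
\begin{enumerate}
\item No strip joining $A_1$ to $A_2$ meets $A_1^+\setminus a_1$, and $d(A_1^+,A_2)>0$.
\item The set $\di A_1\cap\di A_2$ contains a point outside $\Fix(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{Lem:reduced}, the only interstice shared by $A_1$ and $A_2$ is the one adjacent to $Z$. It lies in $Y^-$, which gives the first assertion of (1).

Suppose that $x\in A_1$ is very close to $A_2$. A short transversal from $x$ to $A_2$ lies in $\overline C$, since by (L2) a leaf crossing its interior would separate $A_1$ from $A_2$. By cocompactness, the arcs in $\overline C$ that meet a gut and join distinct boundary leaves have length bounded below. So the transversal lies in the shared interstice and misses $Z$. Hence $x\notin A_1^+$.

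For (2), take fibers of this interstice with lengths tending to zero. Their distances from $Z$ tend to infinity, because $A_1$ and $A_2$ are disjoint closed $g$-invariant sets. Apply powers of $g$ so that their projections to the axis stay bounded. They then accumulate at a point as required.
\end{proof}

\section{Tentacles}\label{Sec:tentacles}

In this section $\Lambda$ is genuine but need not be tight. We keep the notation of Section~\ref{Sec:four} and establish the central result of the paper.

\begin{thm}[No triple points]\label{Thm:triple}
For every strip $Z$, we have $\di V_1\cap\di V_2\cap\di Y^+=\Fix(g)$.
\end{thm}

Suppose that the intersection contains a point $\xi\notin\Fix(g)$. Every small half-space about $\xi$ misses $Z$ and meets the three regions. Being connected, it meets $A_1$, $A_2$ and $A_1^+\cup A_2^+$. After exchanging the indices if necessary, we have
\begin{equation}\label{Eqn:xi}
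\xi\in\di A_1^+\cap\di A_2 .
\end{equation}
We assume \eqref{Eqn:xi} until the end of the proof.

\subsection{Growing tentacles}

\begin{const}[Small translates of the strip]\label{Const:small}
Since $G$ is cocompact, $\xi$ is a conical limit point. So there are $h_n\in G$ and distinct $p,q\in\Sph$ such that $h_n\xi\to p$, while $h_n\to q$ locally uniformly on $(\HH^3\cup\Sph)\setminus\{\xi\}$. In particular, the closures of the strips $Z_n=h_nZ$ converge to $q$.

By Theorem~\ref{Thm:KM}, choose a quasi-Fuchsian closed surface group $\Gamma<G$ whose limit circle bounds open disks $\Omega_p\ni p$ and $\Omega_q\ni q$. We may assume that $\Gamma$ preserves each disk, so that $\HH^3/\Gamma\cong S\times\RR$ with $S$ closed and orientable. Let $P\subset\HH^3$ be the preimage of a level surface that has been made transverse to the lamination.

Choose a half-space $U$ about $q$ whose closure is disjoint from its other $\Gamma$-translates, from $P$, and from the convex hull of the limit circle. After passing to a subsequence, $h_n\xi\in\Omega_p$ for all $n$, and $U$ is a neighborhood of the closure of each $Z_n$. We may also assume that these closures are pairwise disjoint. Indeed, distinct strips are disjoint, and axes of elements of $G$ that share an endpoint coincide.
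\end{const}

Let $X$ be $h_nA_1^+$ or $h_nA_2$. A \emph{tentacle} in $X$ is a proper ray in $X$ that starts on $Z_n$ and lies in $P$ outside a compact set.

\begin{lem}[Tentacles exist]\label{Lem:tentacle}
For every $n$, each of $h_nA_1^+$ and $h_nA_2$ contains a tentacle.
\end{lem}

\begin{proof}
Since $P$ misses $Z_n$, the set $X\cap P$ is a properly embedded $1$-manifold without boundary. It suffices to show that it contains a line.

Suppose that all its components are circles. Their lengths are bounded by Lemma~\ref{Lem:circles}. Leafwise loops of bounded length have leafwise null-homotopies of bounded diameter: translates of such loops subconverge to a loop in a leaf, and a null-homotopy of the limit lifts to nearby leaves. So the circles bound disks of bounded diameter in $X$.

The complement in $X$ of the outermost closed disks is connected and misses $P$. Therefore $X$ lies in a bounded neighborhood of one component of $\HH^3\setminus P$, and $\di X$ misses $\Omega_p$ or $\Omega_q$. But $\di X$ contains $h_n\xi\in\Omega_p$ and $h_n\Fix(g)\subset\Omega_q$.
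\end{proof}

\subsection{Slicing surfaces}
An arc in $Z$ is a \emph{rung} if it is properly embedded and joins $a_1$ to $a_2$.

\begin{lem}[Meridian planes]\label{Lem:meridian}
There is a properly embedded plane $\Pi$ that meets $Z$ transversely in a single rung and agrees, outside a compact set, with a geodesic plane orthogonal to the axis of $g$.
\end{lem}

\begin{proof}
In the open solid torus $\HH^3/\langle g\rangle$, take a round tube about the closed geodesic that contains $Z/\langle g\rangle$ in its interior. We may assume that its boundary is transverse to the properly embedded annulus $A_1/\langle g\rangle$. This annulus meets the boundary of the tube in at least one curve that is essential in the annulus. Thus $a_1/\langle g\rangle$ is isotopic to a simple curve on the boundary of the tube that generates its fundamental group, and hence to the closed geodesic.

By isotopy extension, an orthogonal geodesic plane can be moved, with compact support, to meet $a_1/\langle g\rangle$ transversely once. It then meets a thin collar of that curve in $Z/\langle g\rangle$ in one arc. A further isotopy expands this collar to all of $Z/\langle g\rangle$. Let $\Pi$ be a lift of the resulting plane.
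\end{proof}

\begin{const}[The slicing surface]\label{Const:slice}
Fix $m>6|\chi(S)|$, and choose the two tentacles of Lemma~\ref{Lem:tentacle} for each $n\le m$. Their projections to $\HH^3/\Gamma$ lie in a compact set.

For each ideal endpoint $z$ of each $Z_n$, $n\le m$, choose a small half-space $U_z\subset U$ about $z$. Take these half-spaces pairwise disjoint, and disjoint from the other chosen strips and from all $\Gamma$-translates of the tentacles. For a suitable large positive or negative $k$, the plane $\Pi_z=h_ng^k\Pi$ and the corresponding geodesic plane both cut off neighborhoods of $z$ contained in $U_z$.

Let $D$ be the closed $R$-neighborhood of the convex hull of the limit circle of $\Gamma$. Take $R$ so large that the interior of $D$ contains
\begin{itemize}
\item all the chosen tentacles;
\item a ball outside which each $\Pi_z$ agrees with its geodesic plane;
\item the part of each $Z_n$, $n\le m$, between its two planes $\Pi_z$.
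\end{itemize}
Let $\Sigma_0$ be the component of $\partial D$ facing $\Omega_q$. By convexity, $\Pi_z\cap D$ is a disk, and its boundary bounds a disk in $\Sigma_0\cap U_z$. Replace the latter disk by the former, for each $z$ and $\Gamma$-equivariantly.

We obtain a properly embedded $\Gamma$-invariant plane $\Sigma$ with $\Sigma/\Gamma\cong S$. It misses the tentacles. It meets each $Z_n$, $n\le m$, transversely in exactly two rungs, and the tentacles of $Z_n$ start between these rungs. Near the rungs, $\Sigma$ is transverse to $\tL$. By a small equivariant isotopy supported elsewhere, we make it transverse everywhere and keep the properties just listed.
\end{const}

For each $n\le m$, let $\delta_n$ be one of the two rungs of $\Sigma\cap Z_n$.

\begin{lem}[Tentacles force lines]\label{Lem:lines}
Both endpoints of $\delta_n$ lie on noncompact leaves of the lamination $\Sigma\cap\tL$. Moreover, the half-leaf that enters $h_nA_1^+$ at $\delta_n$ never returns to $h_na_1$.
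\end{lem}

\begin{proof}
The plane $\Sigma$ crosses the line $h_na_i$ at exactly two points, which bound a segment $\sigma_i$ containing the initial point of a tentacle.

If the half-leaf returned to $h_na_1$, it would do so at the other endpoint of $\sigma_1$. It would then cut off a compact part of $h_nA_1^+$ containing $\sigma_1$. The tentacle in $h_nA_1^+$ misses $\Sigma$, so it could not leave this compact set. This contradicts its properness.

Similarly, a circle of $\Sigma\cap h_nA_2$ through one endpoint of $\sigma_2$ would pass through the other. It would bound a disk in $h_nA_2$ containing $\sigma_2$, and so would trap the second tentacle.
\end{proof}

\subsection{No triple points}

\begin{proof}[Proof of Theorem~\ref{Thm:triple}]
Identify $\Sigma/\Gamma$ with $S$. By (L2), the circles in $\Sigma\cap\tL$ form an open subset. Delete them and project the rest to obtain a lamination $\lambda$ of $S$. By Lemma~\ref{Lem:lines}, the rungs $\delta_1,\dots,\delta_m$ project to disjoint arcs that meet $\lambda$ exactly at their endpoints. Co-orient $\delta_n$ toward $h_nY^+$. Cut $S$ along $\lambda$ and these arcs, and use the terminology of Appendix~\ref{App:surf}.

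No piece is a disk without spikes, since $\lambda$ has no null-homotopic closed leaf. A disk with one spike would lift to $\Sigma$. If the spike were a rung, this rung would join a leaf to itself. If it were a cusp, one leaf would contain two distinct plaques of a chart, contrary to (L2). So no piece is a disk with fewer than two spikes.

Since $m>6|\chi(S)|$, Lemma~\ref{Lem:count} shows that the positive side of some $\delta_n$ lies on a disk with exactly two spikes. Lift this disk to $\Sigma$, next to $\delta_n$. Its two leafwise edges start at the endpoints of $\delta_n$. One lies in $h_nA_2$. By Lemma~\ref{Lem:lines}, the other lies in $h_n(A_1^+\setminus a_1)$, apart from its initial point.

If the second spike is a cusp, then $d(h_nA_1^+,h_nA_2)=0$. If it is a rung, then a strip joining $h_nA_1$ to $h_nA_2$ meets $h_n(A_1^+\setminus a_1)$. Both contradict Lemma~\ref{Lem:halves}(1).
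\end{proof}

\begin{cor}[Uniform version]\label{Cor:uniform}
There is $R_0$ such that, for every strip $Z$, each half-space at distance at least $R_0$ from $Z$ misses one of $V_1$, $V_2$, $Y^+$.
\end{cor}

\begin{proof}
There are finitely many orbits of strips, so we may fix $Z$. Suppose that half-spaces $H_n$ meet all three regions and $d(H_n,Z)\to\infty$. Apply powers of $g$ so that some point of each $H_n$ projects into a fixed segment of the axis. The visual diameters of the $H_n$ tend to zero, so they subconverge to a point outside $\Fix(g)$. This contradicts Theorem~\ref{Thm:triple}.
\end{proof}

\section{Limit Sets of Genuine Laminations}\label{Sec:limit}

We now prove Theorem~\ref{Thm:small}. Again, $\Lambda$ is genuine but need not be tight.

\begin{prop}[No full sides]\label{Prop:nofull}
No side of a gut region is full.
\end{prop}

\begin{proof}
Let $A$ be a boundary leaf of a gut region. It meets some gut $Q$, since every interstice has a strip. If the face $A\cap Q$ is all of $A$, then its stabilizer is quasi-Fuchsian by Lemma~\ref{Lem:faceQC}, and $\di V(A)$ is a disk.

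Otherwise, a strip of $Q$ joins $A$ to another leaf $B$. The face $B\cap Q$ has a second strip $Z$, which misses $A$ by Lemma~\ref{Lem:reduced}. Hence $V(A)\subset Y^+(Z)$. By Theorem~\ref{Thm:triple}, the point given by Lemma~\ref{Lem:halves}(2) for $Z$ is not in $\di Y^+(Z)$.
\end{proof}

The passage from one such leaf to a dimension bound follows Fenley's argument for foliations \cite{Fen98}.

\begin{proof}[Proof of Theorem~\ref{Thm:small}]
Let $C$ be a gut region. Its stabilizer is the fundamental group of an aspherical $3$-manifold with nonempty boundary, so it is not $G$. Choose a translate $C'\neq C$. Let $V$ be the side of $C$ containing $C'$, and $V'$ the side of $C'$ containing $C$. Then $V\cup V'=\HH^3$. By Proposition~\ref{Prop:nofull}, $V$ misses a half-space and also contains one. This proves the first assertion.

By Lemma~\ref{Lem:shrink} and compactness, there are finitely many translates of $V$ such that every half-space whose boundary meets a fixed compact fundamental domain contains one of them. Hence there is $R$ with the following property. For each half-space $H$ and each $x\in\partial H$, some translate $hV\subset H$ contains a half-space within distance $R$ of $x$.

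Take $H$ over a round disk of small radius $r$, and let $x$ be the top of $\partial H$. The inner half-space lies over a disk of radius at least $cr$, where $c>0$ depends only on $R$. A given leaf $L$ is not contained in $H$ once $r$ is small, so it misses the interior of $hV$. Thus $\di L$ is porous at all small scales, with a constant independent of $L$. The dimension bound follows by the usual box count.
\end{proof}

\section{Disjoint Sides}\label{Sec:disjoint}

In this section $\Lambda$ is tight and genuine. Our aim is the following finiteness statement.

\begin{thm}[Finitely many large sides]\label{Thm:finite}
Let $H,H'$ be half-spaces with disjoint closures in $\HH^3\cup\Sph$. Then there is no infinite family of pairwise disjoint sides that all meet both $H$ and $H'$.
\end{thm}

\subsection{Three sides of a gut region}

\begin{lem}[A face attached to a triple]\label{Lem:catch}
There is $R_1$ with the following property. Given three distinct sides of a gut region $C$, there is a face $F$ of a gut of $C$, lying in the boundary of one of them, such that every half-space meeting all three sides comes within $R_1$ of $F$.
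\end{lem}

\begin{proof}
Choose $R_1>0$ so that a set at distance more than $R_1$ from a face is at distance at least $R_0$ from every strip on that face. Write the sides as $V(A)$, $V(B)$, $V(D)$. We claim that, after relabeling, there is a face $F\subset A$ such that for every strip $Z$ on $F$,
\begin{equation}\label{Eqn:face}
V(B)\not\subset Y^-(Z),\quad\text{and at least one of $V(B)$, $V(D)$ lies in $Y^+(Z)$.}
\end{equation}

Suppose first that the subtrees $T_A,T_B,T_D$ intersect pairwise. Then they have a common vertex. It is a gut $Q$, because an interstice meets only two leaves. Put $F=A\cap Q$. For a strip $Z$ on $F$, each of $B,D$ either meets $Z$ or has its side in $Y^+(Z)$, and at most one of them meets $Z$. So \eqref{Eqn:face} holds.

Otherwise we may assume that $T_A\cap T_B=\varnothing$. Let $Q$ be the vertex of $T_A$ nearest to $T_B$. It is a gut, because all the strips of an interstice in $T_A$ meet $A$. Put $F=A\cap Q$. The path from $Q$ to $T_B$ begins with a strip that is not on $F$. Hence $V(B)\subset Y^+(Z)$ for every $Z$ on $F$. This proves the claim.

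Now let $H$ be a half-space that meets the three sides, and suppose that $d(H,F)>R_1$. Take a path in $H$ from $V(A)$ to $V(B)$. Its last point in $V(A)$ lies in $A\setminus F$, so the path then enters the interior of $Y^-(Z)$ for some strip $Z$ on $F$. By \eqref{Eqn:face} it later reaches $\partial Y^-(Z)$. It misses $Z$ and does not return to $A$, so it meets the second leaf joined by $Z$. Thus $H$ meets both sides $V_1,V_2$ associated with $Z$. It also meets $Y^+(Z)$ by \eqref{Eqn:face}, contrary to Corollary~\ref{Cor:uniform}.
\end{proof}

\subsection{Finitely many large sides}

\begin{proof}[Proof of Theorem~\ref{Thm:finite}]
All geodesic segments from the $R_1$-neighborhood of $H$ to that of $H'$ meet a fixed compact set. By Lemma~\ref{Lem:faceQC} and local finiteness, only finitely many faces come within $R_1$ of both $H$ and $H'$. Each of these faces determines a side of its gut region. Let $\mathcal V$ be this finite set of sides.

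Suppose that there is an infinite family as in the statement. Three of its members are contained in exactly the same elements of $\mathcal V$. By Lemma~\ref{Lem:center}, they lie in three distinct sides of one gut region. These three sides meet both $H$ and $H'$, so one of them belongs to $\mathcal V$ by Lemma~\ref{Lem:catch}. It contains exactly one of the three members, a contradiction.
\end{proof}

\section{Nested Sides}\label{Sec:nested}

It remains to treat nested sequences and to assemble the proof of Theorem~\ref{Thm:main}.

\subsection{Ends}
Let $\Lambda$ be tight and genuine. An \emph{end} $e$ is a decreasing sequence of sides $W_n$ with empty intersection. Two sequences define the same end if each term of either one contains a term of the other. The \emph{impression} of $e$ is
\[
K_e=\bigcap_n\,(W_n\cup\di W_n).
\]
It is a nonempty continuum in $\Sph$, and the $W_n$ converge to it in $\HH^3\cup\Sph$.

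Sides missing a common point are disjoint or nested, so distinct ends have disjoint terms. From an infinite set of ends we can extract an infinite family of pairwise disjoint sides, each a term of one of these ends. To see this, take two of the ends and disjoint terms of them. Infinitely many of the ends eventually avoid one of these two terms. Keep that term and continue with those ends.

\begin{lem}[Impressions form a null family]\label{Lem:null}
For each $\varepsilon>0$, only finitely many ends have impression of diameter at least $\varepsilon$.
\end{lem}

\begin{proof}
Cover $\Sph$ by finitely many open round disks of diameter less than $\varepsilon/3$. If the lemma failed, infinitely many ends would have impressions meeting the same two disks with disjoint closures. All their terms meet the half-spaces over these disks. This contradicts Theorem~\ref{Thm:finite}.
\end{proof}

The next proof uses an Euler characteristic argument in the spirit of Gottlieb's theorem \cite{Got65}.

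\begin{prop}[Ends land]\label{Prop:land}
Every impression is a point.
\end{prop}

\begin{proof}
Suppose that $K_e$ is not a point, where $e=(W_n)$. Let $\cH\subset\HH^3$ be its convex hull, and let $J<G$ be the stabilizer of $e$. For large $n$, the side $W_n$ misses a given gut region and so lies in one of its sides. Thus $K_e\ne\Sph$ by Proposition~\ref{Prop:nofull}.

We first show that $J$ acts cocompactly on $\cH$. Let $B$ be a closed ball with $GB=\HH^3$. If $h\cH$ meets $B$, then the diameter of $K_{he}$ is bounded below. By Lemma~\ref{Lem:null}, such elements $h$ lie in finitely many cosets $h_iJ$. Hence $\cH\subset\bigcup_iJh_i^{-1}B$.

Let $\widetilde N$ be the closed $1$-neighborhood of $\cH$, and put $N=\widetilde N/J$. This is a compact $3$-manifold. Its boundary is homeomorphic to $(\Sph\setminus K_e)/J$, which is nonempty and carries the Poincar\'e metric. Therefore
\begin{equation}\label{Eqn:chi}
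\chi(N)=\tfrac12\chi(\partial N)<0 .
\end{equation}

Let $\rho\colon\HH^3\to\cH$ be the nearest point projection. It extends continuously to the sphere and fixes $K_e$. So the sets $\rho(W_n)$ leave every compact subset of $\HH^3$. Lift a triangulation of $N$ to $\widetilde N$. We choose, $J$-equivariantly, a side $W_\sigma$ for each simplex $\sigma$ such that
\begin{itemize}
\item $W_\sigma$ contains some $W_n$;
\item $\rho(W_\sigma)\cap\sigma=\varnothing$;
\item $W_\tau\subset W_\sigma$ whenever $\tau$ is a face of the simplex $\sigma$.
\end{itemize}
This is done by downward induction on dimension. For a representative $\tau$ of each orbit, take $W_\tau=W_n$ with $n$ large. This is possible because $\tau$ lies in finitely many simplices and $J$ fixes $e$.

Sides are contractible, and $J$ acts freely on the simplices. Working up the skeleta, we obtain a continuous $J$-equivariant map $\varphi\colon\widetilde N\to\HH^3$ with $\varphi(\sigma)\subset W_\sigma$ for all $\sigma$. Then $\rho\circ\varphi$ has no fixed point. The unit vector at $x$ pointing to $\rho(\varphi(x))$ defines a nowhere vanishing vector field on $N$. By convexity, it points strictly inward along $\partial N$. The Poincar\'e--Hopf theorem gives $\chi(N)=0$, contradicting \eqref{Eqn:chi}.
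\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Let $\Lambda$ be tight and genuine. We claim that its leaves are uniformly quasiconvex. Otherwise there are leaves $L_n$, points $x_n,y_n\in L_n$, and points $o_n$ on the geodesic $[x_n,y_n]$ with $d(o_n,L_n)\to\infty$. After translating and passing to a subsequence, $o_n$ converges to a point $o\in\HH^3$, and $x_n,y_n$ converge to distinct points $x,y\in\Sph$. Let $W_n$ be the side of $L_n$ missing $o$. Then $d(o,W_n)\to\infty$.

By Ramsey's theorem, we may assume that the $W_n$ are pairwise disjoint or pairwise nested. The first case contradicts Theorem~\ref{Thm:finite}, applied to small half-spaces about $x$ and $y$. In the second case, a decreasing subsequence defines an end whose impression contains $x$ and $y$. This contradicts Proposition~\ref{Prop:land} and proves the claim.

Let $r$ be the quasiconvexity constant. Given two points of a leaf $L$, subdivide the geodesic between them into segments of length at most $1$, and move each division point by at most $r$ into $L$. Consecutive points are then within $2r+1$ of each other. By Lemma~\ref{Lem:proper}, their distance in $L$ is uniformly bounded. So $\Lambda$ has uniformly quasigeodesic leaves.

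Next, let $\Lambda$ be tight, and suppose that some leaf is not full. Then one of its sides misses a half-space. By Lemma~\ref{Lem:shrink}, this side has three pairwise disjoint translates, so $\Lambda$ is genuine by Lemma~\ref{Lem:center}. This proves the dichotomy.

Finally, let $\Lambda$ have uniformly quasigeodesic leaves. Two convergent sequences that lie pairwise in common leaves are joined by leafwise paths of bounded length. These paths subconverge to a leafwise path, so $\Lambda$ is tight. Its leaves are quasi-isometric to $\HH^2$ \cite{Cand93}, so their limit sets are Jordan curves. By the previous paragraph, $\Lambda$ is genuine.
\end{proof}

\appendix
\section{Laminations on closed surfaces}\label{App:surf}

We record the two facts about surfaces used in Section~\ref{Sec:tentacles}. They are versions, for laminations that need not be geodesic, of the finiteness of principal regions \cite[Chapter~4]{CB88}.

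Let $\lambda$ be a nonempty nowhere dense lamination of a closed orientable surface $S$ with $\chi(S)<0$. It has a train track neighborhood $\mathcal N$, foliated by compact \emph{ties} transverse to $\lambda$, and $S\setminus\mathcal N$ has finitely many components.

\begin{lem}\label{Lem:circles}
The null-homotopic closed leaves of $\lambda$ have bounded length.
\end{lem}

\begin{proof}
A disk has no line field transverse to its boundary. So the disk bounded by such a leaf contains a nonempty set of components of $S\setminus\mathcal N$. Two leaves that enclose the same set are nested and cobound an annulus in $\mathcal N$. Every tie segment in this annulus joins its two boundary curves, since otherwise it would cut off a half-disk of nonzero index. Hence the two leaves follow the same closed train path. Only finitely many train paths occur.
\end{proof}

Let $\delta_1,\dots,\delta_m$ be disjoint co-oriented arcs that meet $\lambda$ transversely and exactly at their endpoints. A \emph{piece} is the path completion of a component of $S\setminus(\lambda\cup\delta_1\cup\dots\cup\delta_m)$. Since $\mathcal N\setminus\lambda$ is an interval bundle, each piece has finite topological type. Each of its ends is a \emph{cusp}, that is, a half-strip between two leaves in which the lengths of the ties tend to zero.

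A \emph{spike} of a piece is a cusp or a boundary edge coming from some $\delta_j$. A piece $X$ with $k(X)$ spikes has \emph{index} $\chi(X)-k(X)/2$. Regions that are unions of ties have index zero, and cutting along an arc preserves the total index. So all but finitely many pieces have index zero, and by the Poincar\'e--Hopf theorem the indices sum to $\chi(S)$.

\begin{lem}\label{Lem:count}
Suppose that no piece is a disk with fewer than two spikes. If $m>6|\chi(S)|$, then the positive side of some $\delta_j$ lies on a disk with exactly two spikes.
\end{lem}

\begin{proof}
By assumption, no piece has positive index. If a piece $X$ has index $-t<0$, then $t\ge1/2$ and
\[
k(X)=2\chi(X)+2t\le 2+2t\le 6t .
\]
So the pieces of negative index have at most $6|\chi(S)|$ spikes in total. The positive side of some $\delta_j$ therefore lies on a piece of index zero. A piece of index zero that has a spike is a disk with exactly two spikes.
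\end{proof}

\begin{thebibliography}{Cand93}

\bibitem[Ago99]{Ago99} I.~Agol, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, arXiv:math/9906182.

\bibitem[Ago04]{Ago04} I.~Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[Bon86]{Bon86} F.~Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. (2) \textbf{124} (1986), 71--158.

\bibitem[Cal00]{Cal00} D.~Calegari, \emph{The geometry of $\RR$-covered foliations}, Geom. Topol. \textbf{4} (2000), 457--515.

\bibitem[Cal01]{Cal01} D.~Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. \textbf{1} (2001), 579--585.

\bibitem[Cal03]{Cal03} D.~Calegari, \emph{Problems in foliations and laminations of 3-manifolds}, Proc. Sympos. Pure Math. \textbf{71} (2003), 297--335; arXiv:math/0209081.

\bibitem[CD03]{CD03} D.~Calegari and N.~Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. \textbf{152} (2003), 149--204.

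\bibitem[CG06]{CG06} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 385--446.

\bibitem[Can96]{Can96} R.~Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35} (1996), 751--778.

\bibitem[Cand93]{Cand93} A.~Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{26} (1993), 489--516.

\bibitem[CT07]{CT07} J.~Cannon and W.~Thurston, \emph{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007), 1315--1355.

\bibitem[CB88]{CB88} A.~Casson and S.~Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem[Fen92]{Fen92} S.~Fenley, \emph{Quasi-isometric foliations}, Topology \textbf{31} (1992), 667--676.

\bibitem[Fen98]{Fen98} S.~Fenley, \emph{Limit sets of foliations in hyperbolic 3-manifolds}, Topology \textbf{37} (1998), 875--894.

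\bibitem[Fen99]{Fen99} S.~Fenley, \emph{Foliations with good geometry}, J. Amer. Math. Soc. \textbf{12} (1999), 619--676.

\bibitem[Fen02]{Fen02} S.~Fenley, \emph{Foliations, topology and geometry of 3-manifolds: $\RR$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. \textbf{77} (2002), 415--490.

\bibitem[Fen09]{Fen09} S.~Fenley, \emph{Geometry of foliations and flows I: Almost transverse pseudo-Anosov flows and asymptotic behavior of foliations}, J. Differential Geom. \textbf{81} (2009), 1--89.

\bibitem[Fen12]{Fen12} S.~Fenley, \emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry}, Geom. Topol. \textbf{16} (2012), 1--110.

\bibitem[Fen16]{Fen16} S.~Fenley, \emph{Quasigeodesic pseudo-Anosov flows in hyperbolic 3-manifolds and connections with large scale geometry}, Adv. Math. \textbf{303} (2016), 192--278.

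\bibitem[FLT26]{FLT26} S.~Fenley, M.~Landry and S.~Taylor, \emph{Simultaneous universal circles and continuous extension}, arXiv:2607.05703.

\bibitem[GK98]{GK98} D.~Gabai and W.~Kazez, \emph{Group negative curvature for 3-manifolds with genuine laminations}, Geom. Topol. \textbf{2} (1998), 65--77.

\bibitem[GO89]{GO89} D.~Gabai and U.~Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. (2) \textbf{130} (1989), 41--73.

\bibitem[Got65]{Got65} D.~Gottlieb, \emph{A certain subgroup of the fundamental group}, Amer. J. Math. \textbf{87} (1965), 840--856.

\bibitem[Hem76]{Hem76} J.~Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem[KM12]{KM12} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. (2) \textbf{175} (2012), 1127--1190.

\bibitem[Kim26]{Kim26} K.~Kim, \emph{Eclipses on zippers}, arXiv:2604.21792.

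\bibitem[Kue11]{Kue11} T.~Kuessner, \emph{Generalizations of Agol's inequality and nonexistence of tight laminations}, Pacific J. Math. \textbf{251} (2011), 109--172.

\bibitem[Mar13]{Mar13} V.~Markovic, \emph{Criterion for Cannon's conjecture}, Geom. Funct. Anal. \textbf{23} (2013), 1035--1061.

\bibitem[Thu74]{Thu74} W.~Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. \textbf{49} (1974), 214--231.

\bibitem[Thu79]{Thu79} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
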